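# Rapidly decreasing solutions of the unforced Navier–Stokes equations in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge3$ we construct nonzero smooth global solutions of the unforced Navier–Stokes equations whose velocity and pressure stay in the Schwartz class, with every Schwartz seminorm decaying exponentially in time. For $d=3$ this answers a question of Dobrokhotov and Shafarevich. The fastest spatial decay previously known in that dimension was $|x|^{-8}$.

## 1. Introduction

Consider
$$\partial_tU+\operatorname{div}(U\otimes U)+\nabla P=\Delta U,\qquad \operatorname{div}U=0\qquad\text{on }[0,\infty)\times\mathbb R^d. \tag{NS}$$
Even for Schwartz data, the pressure generically creates a tail of size $|x|^{-d-1}$ at once [DS1, BM]. Its asymptotic expansion is studied in [KR, MT, CQX]. Dobrokhotov and Shafarevich asked whether there is any nonzero three-dimensional solution that decreases rapidly as $|x|\to\infty$ ([DS2]; see [B, §1]).

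**Previous results.**

- In the plane, flows with radial vorticity give rapidly decreasing solutions. There are analogues in even dimensions [SSS]. Their nonlinear term is a gradient, so they solve the heat equation.
- For $d=3$, Brandolese [B] used icosahedral symmetry to obtain the pointwise rates $|x|^{-8}$ and $t^{-4}$. In May 2026, Brandolese and Pageard [BP] wrote: "No example of 3D flow decaying faster than $|x|^{-8}$ is known so far."
- Gallay and Wayne [GW] obtained any prescribed algebraic rate in time, in general without improved spatial decay.
- Any algebraic rate in space and time can be reached with an external force [BP]. Zhao [Z] constructed compactly supported stationary distributional solutions, which the energy identity prevents from being smooth.

**Theorem.** *Let $d\ge3$ and $2<p\le\infty$. Let $\phi$ be a real divergence-free Schwartz field whose Fourier transform vanishes near $0$. There is $c>0$ such that, for every sufficiently small $\varepsilon>0$, (NS) has a real smooth solution $(U_\varepsilon,P_\varepsilon)$ with*
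$$\sup_{t\ge0,\;x\in\mathbb R^d}e^{ct}(1+|x|)^n\,|\partial_{t,x}^\alpha(U_\varepsilon,P_\varepsilon)|<\infty\qquad\text{for all }n,\alpha, \tag{1.1}$$
*and $\|U_\varepsilon(0)-\varepsilon\phi\|_{L^p}=o(\varepsilon)$ as $\varepsilon\to0$.*

The range $p>2$ is sharp. Testing the pressure equation against harmonic quadratics shows that (1.1) forces $\int U\otimes U$ to be a scalar matrix. So the statement fails for $p=2$ whenever $\int\phi\otimes\phi$ is not scalar.

For such $\phi$ our solutions are not heat flows. Indeed, the Fourier transform near $0$ shows that $\operatorname{div}(\phi\otimes\phi)$ is not a gradient. By the $L^p$ convergence, neither is $\operatorname{div}(U_\varepsilon\otimes U_\varepsilon)(0)$ for small $\varepsilon$.

**Method.** We start from two ideas of McOwen and Topalov [MT]. In spaces where each derivative gains a power of $|x|^{-1}$, the Laplacian is of lower order at infinity, so the far field can be computed order by order. Moreover, the far-field coefficients are holomorphic in the data, and in time on sectors $|\arg t|<\vartheta<\pi/2$.

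We construct solutions that reach the limiting angle $\pi/2$. Their far-field coefficients are Laplace transforms $\int e^{-t\mu}E_h(\mu)\,d\mu$, indexed by harmonic polynomials $h$. We cancel $E_h(\mu)$ using the self-interaction of a small wave with frequency $|\xi|^2=\mu/2$ and large angular momentum. Only the data are changed, and every iterate is an exact solution.

The moment criterion for rapid decay goes back to [BM]. The quadratic correction follows Nash [N] and De Lellis–Székelyhidi [DLS]. Section 2 combines a Lyapunov–Perron splitting, local smoothing [KPV], and the vector field method for quadratic Schrödinger equations (compare [HMN]).

## 2. The equation at imaginary time

Write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $D=-i\nabla$, and let $\mathbb P$ be the Leray projector. The Fourier transform in $x$ is unitary. Fields are complex, and products involve no conjugation. With $t=is$ and $H=i\partial_s$, (NS) becomes
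$$Hu=-\Delta u+\mathbb P\operatorname{div}(u\otimes u),\qquad\operatorname{div}u=0,\qquad s\in\mathbb R. \tag{2.1}$$

The *spectrum* of $g(s)=\int e^{-is\mu}\tilde g(\mu)\,d\mu$ is the support of the distribution $\tilde g$. Bounded functions with spectrum in $[0,\infty)$ are the boundary values, at $t=is$, of bounded holomorphic functions on $\operatorname{Re}t>0$. Hence lower bounds for their spectra add under multiplication.

Fix a smooth $\eta_0$ that vanishes for $\mu\le5/2$ and equals $1$ near $[3,\infty)$. On functions with spectrum in $[3,\infty)$, the inverse of $H$ is $H^{-1}=\eta_0(H)/H$. This symbol and all its derivatives lie in $L^2$, so its kernel is integrable against every power of $\langle s\rangle$. Thus
$$H^{-1}\text{ preserves every bound }|g(s)|\lesssim\langle s\rangle^\gamma,\quad\gamma\in\mathbb R. \tag{2.2}$$

### 2.1. Linear estimates

Fix real smooth cutoffs $\chi$ and $\eta$. The function $\chi(\xi)$ is radial, equals $1$ for $|\xi|^2\le4$, and vanishes for $|\xi|^2\ge5$. The function $\eta(\mu)$ vanishes for $\mu\le11/2$ and equals $1$ near $[6,\infty)$. For a matrix field $G$, put $F=-\mathbb P\operatorname{div}G$ and define
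$$\mathcal IF=\int_0^se^{i(s-s')\Delta}F(s')\,ds',\qquad \mathcal BG=i\,\mathcal I(1-\chi(D))F+\frac{\chi(D)\eta(H)}{-\Delta-H}F.$$
Set $B(u,w)=\frac12\mathcal B(u\otimes w+w\otimes u)$.

If $G\in L^2_{s,x}$ has spectrum in $[6,\infty)$, then
$$(-H-\Delta)\mathcal BG=F,\qquad \mathcal BG\text{ has spectrum in }[4,\infty). \tag{2.3}$$
For the second assertion, fix $\xi$. The ODE satisfied by the Duhamel term confines its spectrum to $[6,\infty)\cup\{|\xi|^2\}$, and this term vanishes for $|\xi|^2\le4$.

Let $Z$ range over the fields
$$\partial_j,\qquad S=x\cdot\nabla+2s\partial_s,\qquad\Omega_{jk}=x_j\partial_k-x_k\partial_j,$$
acting componentwise. The symbol $Z^\alpha$ denotes an ordered word of length $|\alpha|$. We will use the identity
$$|x|^2\partial_k=x_k(x\cdot\nabla)+\sum_jx_j\Omega_{jk}. \tag{2.4}$$

The entries of $\mathcal B$ are sums of operators of two types.

- **Type I:** $T=\mathcal I\,p_1(D)$, where $p_1$ is a smooth symbol of order one vanishing for $|\xi|^2\le4$.
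- **Type II:** $T=p_2(D)p_3(D,H)$. Here $p_2$ is homogeneous of degree one and smooth away from $0$. The symbol $p_3$ is smooth, is supported in $\{|\xi|^2\le5,\ \mu\ge5\}$, and satisfies $|\partial_\xi^\alpha\partial_\mu^jp_3|\lesssim\mu^{-1-j}$.

Conjugating by translations, rotations and parabolic dilations and differentiating shows that $[Z,T]$ is a finite sum of operators of the same type as $T$.

Let $J=x+2is\nabla=e^{is\Delta}xe^{-is\Delta}$. If $\hat g$ vanishes for $|\xi|<1$, applying (2.4) to the Fourier transform of $e^{-is\Delta}g$ gives
$$\|Jg\|_2\lesssim\|(x\cdot\nabla+2is\Delta)g\|_2+\sum\|\Omega_{jk}g\|_2+\|g\|_2. \tag{2.5}$$

We use the following local smoothing estimates [KPV; LP, §4.3], where $x'$ denotes the variables other than $x_j$:
$$\begin{aligned}\||D_j|^{1/2}e^{is\Delta}a\|_{L^\infty_{x_j}L^2_{s,x'}}&\lesssim\|a\|_2,\\ \||D_j|^{1/2}\mathcal IF\|_{L^\infty_sL^2_x}+\|\partial_j\mathcal IF\|_{L^\infty_{x_j}L^2_{s,x'}}&\lesssim\|F\|_{L^1_{x_j}L^2_{s,x'}}.\end{aligned} \tag{2.6}$$
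Define
$$\|u\|_Y=\|u\|_{L^\infty_sH^{-1/2}_x}+\|\langle x\rangle^{-3/4}u\|_{L^2_{s,x}}.$$

**Lemma 1.** *Let $T$ be of type I or II, and let $n,j\ge0$.*

(a) $\|\langle s\rangle^{-n}TG\|_Y\lesssim\|\langle s\rangle^{-n}\langle x\rangle^{3/4}G\|_{L^2_{s,x}}$.

(b) *If $\|G(s)\|_{H^{j+1}}\le\langle s\rangle^n$, then $\|TG(s)\|_{H^j}\lesssim\langle s\rangle^{n+1}$.*

(c) $\displaystyle\|JTG\|_{L^\infty L^2}\lesssim\sum_{|\alpha|\le2}\|\langle x\rangle^{3/4}Z^\alpha G\|_{L^2_{s,x}}+\sum_{|\alpha|\le1}\|(\langle x\rangle+\langle s\rangle)Z^\alpha G\|_{L^\infty L^2}$.

*Proof.* For type I, write $p_1=\sum_j\xi_j(\xi_jp_1/|\xi|^2)$. The bracketed symbols are bounded with all their derivatives, so they act boundedly on $L^2(\langle x\rangle^{3/2}dx)$. Now (2.6) and Cauchy–Schwarz in $x_j$ give (a) for $n=0$.

The restriction of $TG$ to $|s|\le\tau$ depends only on the same restriction of $G$. Squaring the restricted estimate and integrating against $-d\langle\tau\rangle^{-2n}$ gives (a) for $n>0$. Part (b) is immediate. For (c), use (2.5), the identity
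$$(x\cdot\nabla+2is\Delta)TG=STG-2s\,p_1(D)G,$$
and (a) for $Z^\alpha TG$ with $|\alpha|\le2$.

For type II, write $TG(s)=\int\Gamma(s-s',D)G(s')\,ds'$, where $\Gamma$ is supported in $|\xi|^2\le5$. Apply Plancherel in $\mu$ and Sobolev embedding in $\xi$ to $p_3$, and note that $p_2$ is Lipschitz. This shows that $\langle s\rangle^n\|\Gamma(s,\cdot)\|_{W^{1,\infty}}$ lies in $L^1\cap L^2$ for every $n$. All three estimates follow from Young's inequality. ∎

### 2.2. The solution map

Put $K=4d+8$, and let $X$ be the Banach space with norm
$$\|u\|_X=\sum_{|\alpha|\le K}\|Z^\alpha u\|_Y+\sum_{|\alpha|\le K-3}\|JZ^\alpha u\|_{L^\infty L^2}.$$

**Lemma 2.** *For $|\alpha|\le K/2$,*
$$(\langle x\rangle^{3/2}+\langle s\rangle)|Z^\alpha u|\lesssim\|u\|_X. \tag{2.7}$$
*For $T$ of either type, $\|T(uw)\|_X\le C_T\|u\|_X\|w\|_X$.*

*Proof.* Fix $s$ and suppose $\|g\|_{H^1}+\|Jg\|_2\le1$. Since $Jg=2is\,e^{i|x|^2/4s}\nabla(e^{-i|x|^2/4s}g)$, we have $\|\nabla|g|\|_2\lesssim\langle s\rangle^{-1}$. Also $\|xg\|_2\lesssim\langle s\rangle$. Therefore
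$$\|g\|_{2d/(d-2)}\lesssim\langle s\rangle^{-1},\qquad r^d\int_{\mathbb S^{d-1}}|g(r\theta)|^2d\theta\le2\int|x|\,|g|\,\big|\nabla|g|\big|\,dx\lesssim1.$$
Apply this to $g=Z^\gamma Z^\alpha u(s)$ with $|\gamma|\le d$, which is allowed because $K/2+d\le K-3$. Sobolev embedding on $\mathbb R^d$ and on the sphere gives (2.7).

In each Leibniz term of $Z^\alpha(uw)$ with $|\alpha|\le K$, one factor carries at most $K/2$ fields. Bound that factor by (2.7) and apply Lemma 1(a),(c). ∎

Let $\mathcal D$ be the space of divergence-free Schwartz fields with Fourier support in $\{|\xi|^2\ge3\}$. On such data, $S$ acts as $x\cdot\nabla$. Set $\|a\|_0=\sum_{|\alpha|\le K}\|Z^\alpha a\|_2$. We have $Z^\alpha e^{is\Delta}a=e^{is\Delta}Z^\alpha a$, so (2.5) and (2.6) give $\|e^{is\Delta}a\|_X\lesssim\|a\|_0$.

For $N\ge L\ge1$, let $\mathcal Z$ range over $\partial_j/L$, $S/L$ and $\Omega_{jk}/N$. Define
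$$\|u\|_{X_k}=\sum_{|\alpha|\le k}\frac{\|\mathcal Z^\alpha u\|_X}{|\alpha|!},\qquad\|a\|_{k,L,N}=\sum_{|\alpha|\le k}\frac{\|\mathcal Z^\alpha a\|_0}{|\alpha|!}.$$
The second norm decreases to $\|a\|_0$ as $L,N\to\infty$. By (2.4) in Fourier variables, the norms $\|\cdot\|_{k,1,1}$ define the Schwartz topology on $\mathcal D$.

**Proposition 3.** *There are constants $C_1,r_0>0$ depending only on $d$, with $C_1r_0\le1/4$, thresholds $L_0(k)$, and symmetric $q$-linear maps $\Phi_q$ commuting with rotations, such that*
$$\|\Phi_q(a_1,\dots,a_q)\|_{X_k}\le C_1^q\prod_j\|a_j\|_{k,L,N}\qquad(N\ge L\ge L_0(k)). \tag{2.8}$$
*For $a\in\mathcal D$ with $\|a\|_0\le r_0$, the sum $u=\Phi(a)=\sum_{q\ge1}\Phi_q(a,\dots,a)$ solves $u=e^{is\Delta}a+B(u,u)$ and (2.1). Moreover:*

(a) *If $\operatorname{supp}\hat a\subset\{|\xi|^2\ge\sigma\}$ with $3\le\sigma\le4$, then $u$ has spectrum in $[\sigma,\infty)$.*

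(b) *If $a$ is real, then $u(-s)=\overline{u(s)}$.*

(c) *Let $n\in\{0,4\}$ and $0\le j\le d$. If $w\in X$ solves $w=2B(u,w)+\mathcal BG$ and $\|G(s)\|_{H^{j+2}}\le A\langle s\rangle^n$, then $\|w(s)\|_{H^j}\lesssim A\langle s\rangle^{n+2}$.*

*Proof.* The factorial weights absorb the binomial coefficients in the Leibniz rule. Each commutator of a field $\mathcal Z$ with $\mathcal B$ carries a factor at most $1/L$. Lemma 2 thus gives
$$\|B(u,w)\|_{X_k}\le(C_0+C_k/L)\|u\|_{X_k}\|w\|_{X_k},$$
with $C_0$ independent of $k$. Choose $L_0(k)$ so that this constant is at most $2C_0$.

Put $\Phi_1=e^{is\Delta}$, and let $\Phi_q$ be the symmetrization of $\sum_{0<j<q}B(\Phi_j,\Phi_{q-j})$. There are at most $4^q$ binary trees with $q$ leaves, which proves (2.8). Equation (2.1) and part (a) follow by induction from (2.3). Part (b) holds because $\mathcal B$ commutes with $G(s)\mapsto\overline{G(-s)}$.

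For (c), use the norm $\sum_{|\gamma|\le j+1}\|\langle s\rangle^{-n-2}\partial^\gamma w\|_Y$, which is finite on $X$. By Lemma 1(b), $\mathcal BG$ has norm $O(A)$. By Lemma 1(a) and (2.7), the operator $2B(u,\cdot)$ has norm $O(r_0)$. It can be absorbed if $r_0$ is small. ∎

## 3. The far field

For $u=\Phi(a)$, define $\omega=\operatorname{curl}u$ by $\omega_{jk}=\partial_ku_j-\partial_ju_k$, and put
$$f=\omega u=\operatorname{div}\big(u\otimes u-\tfrac12(u\cdot u)I\big),\qquad\Theta=\frac{N\langle s\rangle}{|x|}.$$
In Lemmas 4 and 5 we assume
$$L\ge L_0(k),\qquad N\ge L^2,\qquad\|a\|_{k,L,N}\le r_0. \tag{3.1}$$
Each estimate holds once $k$ is large enough in terms of its indices. The constants do not depend on $a,L,N$.

**Lemma 4.** *For all integers $j,l,n\ge0$,*
$$|\nabla^j\omega|\lesssim\Theta^{n+j},\qquad|(H/L^2)^l(S/L)^jf|\lesssim\min(1,\Theta)^n. \tag{3.2}$$

*Proof.* The norms $\|g\|_{(k)}=\sum_{|\alpha|\le k}\|\mathcal Z^\alpha g\|_{L^\infty H^d}$ are algebra norms on which $\mathbb P$ is bounded, and $\|u\|_{(k)}\lesssim1$. Induction using (2.1) gives $\|H^lu\|_{(k-2l)}\lesssim L^{2l}$. Since $H^d(\mathbb R^d)\subset C^1_b$, any fixed word in $\mathcal Z$ and $H/L^2$, applied to $u$, $\nabla u$ or $f$, is bounded.

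Now (2.4) and $x\cdot\nabla=S-2s\partial_s$ yield
$$|\nabla^ju|+|\nabla^j\nabla u|\lesssim\Theta^j.$$
This proves the first estimate for $n=0$ and $n=1$. Suppose it holds for $n-1$ and $n$, for all $j$. Taking the curl of (2.1) gives
$$\omega=H^{-1}\big(-\Delta\omega+\operatorname{curl}(\omega u)\big).$$
After applying $\nabla^j$, both terms in parentheses are $O(\Theta^{n+1+j})$. By (2.2), the estimate holds for $n+1$. This is the nonlinear counterpart of the resolvent expansion in [MT, §3].

In particular, $|f|\lesssim\min(1,\Theta)^{4n}$. Apply the interpolation inequality
$$|g^{(j)}(0)|\lesssim\|g\|_{C^0[-1,1]}^{1/2}\|g\|_{C^{2j}[-1,1]}^{1/2}$$
first along the flow of $S/L$ and then along that of $\partial_s/L^2$. In unit time these flows change $\Theta$ by a bounded factor. This gives the second estimate. ∎

Let $\mathcal H_\ell$ be the space of real homogeneous harmonic polynomials of degree $\ell$, with a fixed norm. For $h\in\mathcal H_\ell$, define $M_h=M_h(a)$ and $E_h=E_h(a)$ by
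$$M_h(s)=-\int f\cdot\nabla h\,dx=\int e^{-is\mu}E_h(\mu)\,d\mu.$$
The $M_h$ are the multipole coefficients of the Bernoulli pressure $-\Delta^{-1}\operatorname{div}f$. They vanish for $\ell\le1$, since $f$ is the divergence of an integrable field. In the situation of Proposition 3(a), $E_h$ is supported in $[2\sigma,\infty)$. It is real if $a$ is real.

**Lemma 5.** *For unit $h\in\mathcal H_\ell$, $\nu=\ell+d$, and all $n\ge0$,*
$$|M_h(s)|\lesssim N^\nu L^{2n}\langle s\rangle^{\nu-n}, \tag{3.3}$$
$$|(\mu\partial_\mu/L)^nE_h|+|(\mu/L^2)^nE_h|\lesssim(NL^2)^{\nu+2}. \tag{3.4}$$

*Proof.* By homogeneity, $\int Sf\cdot\nabla h=(2s\partial_s-\nu+1)\int f\cdot\nabla h$. Lemma 4 therefore shows that every function
$$g=(\partial_s/L^2)^l(s\partial_s/L)^jM_h$$
is $O((N\langle s\rangle)^\nu)$. Both $L^{-2n}\partial_s^ng$ and $L^{-n}s^n\partial_s^ng$ are combinations of such functions with bounded coefficients. Hence
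$$|\partial_s^ng|\lesssim N^\nu L^{2n}\langle s\rangle^{\nu-n}.$$
By (2.2), $g=H^{-n}H^ng$ obeys the same bound, which proves (3.3). Taking $n=\nu+2$ gives $\|g\|_{L^1}\lesssim(NL^2)^{\nu+2}$, and Fourier inversion gives (3.4). ∎

**Proposition 6.** *Let $a\in\mathcal D$ be real, with $\|a\|_0\le r_0/2$ and $E_h(a)=0$ for every $h$. Then (NS) has a real solution satisfying (1.1) with $c=1$, and $\|U(0)-a\|_{H^d}\lesssim\|a\|_0^2$.*

*Proof.* For each $k$, condition (3.1) holds with suitable $L,N$. Thus $u$ and its pressure
$$\Pi=-\Delta^{-1}\operatorname{div}\operatorname{div}(u\otimes u)=-\Delta^{-1}\operatorname{div}f-\tfrac12u\cdot u$$
have bounded derivatives of all orders. Call a function *localized* if each of its Schwartz seminorms in $x$ grows at most polynomially in $s$. By Lemma 4, $\omega$ and $f$ are localized.

Suppose $g\in\mathcal S$ annihilates all harmonic polynomials. By the Fischer decomposition, every homogeneous Taylor term of $\hat g$ at $0$ is divisible by $|\xi|^2$. Borel's lemma gives a smooth $g_1$ such that $\hat g-|\xi|^2g_1$ is flat at $0$. Hence $\hat g/|\xi|^2\in\mathcal S$. By the open mapping theorem, $\Delta^{-1}$ is continuous from this closed subspace of $\mathcal S$ into $\mathcal S$.

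The hypothesis allows us to take $g=\operatorname{div}f(s)$. Therefore $\Delta^{-1}\operatorname{div}f$ and $\mathbb Pf$ are localized. Since $\Delta u=\operatorname{div}\omega$, so is
$$u=H^{-1}(-\operatorname{div}\omega+\mathbb Pf),$$
and then so is $\Pi$.

Let $(U,P)(t)$ be the values at real $t\ge0$ of the bounded holomorphic extensions of $(u,\Pi)$. Extension preserves products and turns $H$ into $-\partial_t$, so $(U,P)$ solves (NS). It is given by the Poisson integral. Hence it has bounded derivatives of all orders, and it is real by Proposition 3(b).

We have $(U,P)(t)=e^{-tH}(u,\Pi)|_{s=0}$, where the multiplier matters only near $[3,\infty)$. For $0<t\le1$, use the multiplier $\varphi(t\mu)$, with $\varphi\in\mathcal S(\mathbb R)$ equal to $e^{-\mu}$ for $\mu\ge0$. Each absolute moment of its kernel is bounded uniformly in $t$. For $t\ge1$, use $\eta_0(\mu)e^{-t\mu}$, whose Schwartz seminorms are $O(e^{-2t})$.

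Thus $|U|+|P|\lesssim e^{-2t}\langle x\rangle^{-n}$ for all $n$. Interpolation with the bounded derivatives on unit cubes gives (1.1). Finally, $U(0)-a=B(u,u)|_{s=0}$, and Lemma 2 bounds this term. ∎

## 4. The correction step

**Lemma 7.** *Let $\mathcal V=\bigoplus_{2\le\ell\le\Lambda}\mathcal H_\ell$. There are finitely many vectors $y_j\ne0$, phases $\psi_j(\xi)=y_j\cdot\xi/|\xi|$, and smooth real even tangent fields $e_j$ on $\mathbb S^{d-1}$ with the following properties.*

(i) *Each $e_j$ is supported in a pair of small opposite closed caps, and these pairs are disjoint.*

(ii) *On its caps, $(y_j\cdot\nabla)^3\psi_j\ne0$, and $\Omega_j\psi_j\ne0$ for some rotation field $\Omega_j$.*

(iii) *The functionals*
$$\kappa_j(h)=\int_{\mathbb S^{d-1}}\nabla^2h(\nabla\psi_j(\theta))[e_j(\theta),e_j(\theta)]\,d\theta$$
*span $\mathcal V^*$, and $\sum c_j\kappa_j=0$ for some numbers $c_j>0$.*

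*Proof.* The functionals $h\mapsto\nabla^2h(y)[e,e]$, with $y\ne0$ and $|e|=1$, generate $\mathcal V^*$ as a convex cone. Otherwise some nonzero $h\in\mathcal V$ would have $\nabla^2h\ge0$ everywhere. Its Hessian is traceless, so it would vanish, which is impossible.

Choose finitely many pairs $(y_j,e_j^0)$ that generate this cone. That property is stable under small perturbations of the functionals. Since $d\ge3$, there are unit vectors $\theta_j\perp y_j,e_j^0$. After rotating the triples slightly, the points $\pm\theta_j$ are distinct.

Let $\Omega_j$ rotate the plane spanned by $\theta_j$ and $y_j$. At $\pm\theta_j$ we have
$$\nabla\psi_j=y_j,\qquad(y_j\cdot\nabla)^3\psi_j=-3|y_j|^4,\qquad|\Omega_j\psi_j|=|y_j|.$$
Let $e_j$ be the tangential projection of $e_j^0$, multiplied by an even $L^2$-normalized bump concentrated near $\pm\theta_j$. For small caps, (i) and (ii) hold and the $\kappa_j$ still generate the cone. In particular, $-\sum\kappa_j$ is a nonnegative combination of them, which gives (iii). ∎

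To an integer $m$ and a number $L>1$, associate
$$N=L^{16m},\qquad R=NL^4,\qquad\delta=L^{-m^2}.$$
Call $a$ **$(m,L)$-accurate** if
$$\|E_h(a)\|_\infty\le\delta R^{\ell-2}\qquad\text{for all unit }h\in\mathcal H_\ell,\quad2\le\ell\le m^2. \tag{4.1}$$

**Proposition 8.** *For each $m\ge200K$ there are $k_m$ and $L_m$ with the following property. Let $L\ge L_m$, $L'=L^{1+1/m}$ and $m'\in\{m,m+1\}$, and let $N',R',\delta'$ be associated to $(m',L')$. Suppose $a\in\mathcal D$ is real and $(m,L)$-accurate, with*
$$\|a\|_{k_m,L,N}\le r_0/2,\qquad\operatorname{supp}\hat a\subset\{|\xi|^2\ge\sigma\},\qquad3+1/L\le\sigma\le4.$$
*Then there is a real $v\in\mathcal D$, with Fourier support in $\{|\xi|^2\ge\sigma-1/L\}$, such that $a+v$ is $(m',L')$-accurate and*
$$\|v\|_{k,L',N'}\le C_{k,m}\delta^{1/3}\quad\text{for every }k, \tag{4.2}$$
$$\|v\|_0\le\delta^{1/3},\qquad\|v\|_{L^2}\le\delta^{1/2}L^d,\qquad\|v\|_{L^\infty}\le\delta^{1/2}L^{-4m}. \tag{4.3}$$

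*Proof.* Constants may depend on $m$ and on orders of differentiation, but not on $a$, $\sigma$ or $L$. Comparing exponents gives
$$NL^{16}\le N'\le L^{20m},\qquad\delta^{1/2}N'^{\,3K+4}\le1,\qquad\delta N'^{-1/4}\le\delta'. \tag{4.4}$$
For the last inequality, note that $\delta/\delta'\le L^{3m+3+1/m}$ and $N'^{1/4}\ge L^{4m+4}$.

Call a quantity *negligible* if it is $O(\delta^2)$. Several errors below are $O(L^{A-n/m})$, where $A$ depends only on $m$ and the order $n$ is at our disposal. We fix $n=n(m)$ so that all of them are negligible. We then fix $k_m$ so that Lemmas 4 and 5 apply to the required orders, and finally take $L_m$ large.

Put $\Lambda=(m+1)^2$. Throughout, $h$ is a unit element of $\mathcal H_\ell$ with $2\le\ell\le\Lambda$. The bound (4.1) holds for all these degrees, because for $\ell>m^2$, (3.4) gives
$$\|E_h\|_\infty\le CR^{\ell-2}L^{-2(\ell-2)+(16m+2)(d+4)}\le\delta R^{\ell-2}.$$

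**Step 1: smoothing the error.** Choose a real $\varphi\in\mathcal S(\mathbb R)$ with integral one and all higher moments zero. For $\mu>0$, put
$$\widetilde E_h(\mu)=\int\varphi(\tau)E_h(e^{\tau/L'}\mu)\,d\tau.$$
Integration by parts gives $|(\mu\partial_\mu/L')^k\widetilde E_h|\lesssim\delta R^{\ell-2}$ for *every* $k$. Taylor's formula and (3.4) give $|\widetilde E_h-E_h|\lesssim(L/L')^n(NL^2)^{\nu+2}$.

Choose a real smooth $\beta$ equal to $1$ on $[2\sigma,L'^2]$ and supported in $[2\sigma-2/L,\,2L'^2]$, with $|(\mu\partial_\mu/L')^k\beta|\lesssim1$. Using (3.4) also on the tail $\mu\ge L'^2$, we find that
$$\|E_h-\beta^2\widetilde E_h\|_{L^1}\ \text{ is negligible}. \tag{4.5}$$

**Step 2: the correction.** For $1\le\rho\le L'$, define $g(\rho)\in\mathcal V^*$ by
$$g(\rho)(h)=-(\rho/N')^{\ell-2}\widetilde E_h(2\rho^2)\qquad(h\in\mathcal H_\ell).$$
Since $RL'\le N'$, we have $|(\rho\partial_\rho/L')^kg|\lesssim\delta$. Use Lemma 7, and fix linear maps $\lambda_j:\mathcal V^*\to\mathbb R$ with $\sum\lambda_j(g)\kappa_j=g$ for all $g$. For a large constant $A_m$, define
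$$b_j(\rho)=2\rho^{1-d/2}\beta(2\rho^2)\big(A_m\delta c_j+\lambda_j(g(\rho))\big)^{1/2},$$
extended by zero. The radicand is comparable to $\delta$. Therefore
$$|(\rho\partial_\rho/L')^kb_j|\lesssim\delta^{1/2},\qquad\sum_jb_j^2\kappa_j=4\rho^{2-d}\beta(2\rho^2)^2g(\rho). \tag{4.6}$$
Writing $\xi=\rho\theta$, set
$$v=\sum_jv_j,\qquad\hat v_j(\xi)=b_j(\rho)\,e_j(\theta)\,e^{-iN'\psi_j(\theta)}.$$
This field is divergence-free and has the required Fourier support. It is real because $e_j$ is even and $\psi_j$ is odd.

On the Fourier side, $S$ becomes $-\rho\partial_\rho-d$ and does not differentiate the phase. So each $\partial_x$ or $S$ costs $O(L')$, and each rotation costs $O(N')$. By (4.4),
$$\|v\|_{k,L',N'}\lesssim\delta^{1/2}L'^{d/2}N'^K\le\delta^{1/2}N'^{K+1}\le(\delta/N')^{1/3}. \tag{4.7}$$
Also $\|v\|_{L^2}\lesssim\delta^{1/2}L'^{d/2}$. This proves (4.2) and the first two bounds in (4.3). In particular, both $a$ and $a+v$ satisfy (3.1) at the scales $L',N'$.

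Let $w_0=e^{is\Delta}v$. We claim that, uniformly in $s$,
$$\|\partial^\gamma w_0(s)\|_\infty\lesssim\delta^{1/2}L'^{|\gamma|+d+2}N'^{-1/3}. \tag{4.8}$$
Van der Corput's lemma [St, VIII.1.2] states that if $|\Psi'''|\ge\lambda$ on an interval, then the integral over that interval satisfies
$$\Big|\int e^{i\Psi}A\Big|\lesssim\lambda^{-1/3}(\|A\|_\infty+\|A'\|_1).$$
Apply it on lines parallel to $y_j$, within the convex set where $|\xi|\le L'$ and $\xi/|\xi|$ lies in one cap. The phase is $x\cdot\xi-s|\xi|^2-N'\psi_j$, and Lemma 7(ii) allows $\lambda\gtrsim N'L'^{-3}$. The amplitude contributes $O(\delta^{1/2}L'^{|\gamma|+2})$, and the transverse integration contributes $O(L'^{d-1})$. This proves (4.8) and the last bound in (4.3).

**Step 3: truncating the moments.** By (3.3), $\int_{|s|\ge L'^3}|M_h(a+v)|\,ds$ is negligible. From now on we estimate moments only for $|s|\le L'^3$.

Fix a radial $\zeta\in C_c^\infty$ equal to $1$ on the unit ball. Let $Q_h$ be the symmetric bilinear form with
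$$Q_h(u,u)=\int\big(u\otimes u-\tfrac12(u\cdot u)I\big):\nabla\big(\zeta(x/R')\nabla h\big)\,dx.$$
Then
$$|Q_h(u,w)|\lesssim R'^{\ell-2}\|u\|_2\|w\|_2. \tag{4.9}$$
Put $\mathcal F_h(a)=Q_h(\Phi(a),\Phi(a))=-\int\zeta(x/R')f\cdot\nabla h\,dx$. On $|x|\ge R'$ we have $N'\langle s\rangle/|x|\lesssim1/L'$. By Lemma 4, $M_h-\mathcal F_h$ is therefore negligible at both $a$ and $a+v$.

The function $z\mapsto\mathcal F_h(a+zv)$ is holomorphic and $O(R'^{\ell-2})$ for $|z|\|v\|_0\le r_0/2$. Let $F_1,F_2$ be its Taylor coefficients of orders one and two. Cauchy's estimate and (4.7) give
$$\mathcal F_h(a+v)=\mathcal F_h(a)+F_1+F_2+O\big(\delta N'^{-1}R'^{\ell-2}\big). \tag{4.10}$$

**Step 4: $F_1$ is negligible.** Let $\mathcal L$ be the Lie derivative along $\Omega_j$, which equals $\Omega_j$ plus a constant matrix. It commutes with the Fourier transform and with radial factors, and it preserves tangent fields. For a tangent field $e$ supported in the caps of $e_j$,
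$$e^{-iN'\psi_j}e=\frac{i}{N'}\Big[\mathcal L\Big(e^{-iN'\psi_j}\frac{e}{\Omega_j\psi_j}\Big)-e^{-iN'\psi_j}\mathcal L\Big(\frac{e}{\Omega_j\psi_j}\Big)\Big].$$
Iterating gives $v_j=N'^{-n}\sum_{l\le n}\mathcal L^lv_{j,l}$. Each $v_{j,l}\in\mathcal D$ has the form of $v_j$, with $e_j$ replaced by another fixed tangent field. Hence $\|v_{j,l}\|_0\lesssim1$.

By (2.8) and (4.9), $\mathcal F_h$ is a sum of symmetric $q$-linear forms $\mathcal F_{h,q}$, of norm $O(qC_1^qR'^{\ell-2})$ with respect to $\|\cdot\|_0$. We have $F_1=\sum_qq\,\mathcal F_{h,q}(v,a,\dots,a)$.

These forms are invariant under simultaneous rotation of $h$ and all their arguments. We can therefore move $\mathcal L^l$ from $v_{j,l}$ onto $h$ and the copies of $a$, producing at most $q^l$ terms. Rotation fields are bounded on $\mathcal H_\ell$, and $\|\mathcal L^la\|_0\lesssim N^l$ for $l\le n$. At most $n$ arguments are differentiated in each term. Thus
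$$|F_1|\lesssim(N/N')^nR'^{\ell-2}\sum_qq^{n+2}4^{-q},$$
which is negligible.

**Step 5: reducing $F_2$ to the free wave.** Write $\Phi(a+zv)=u+zw_1+z^2w_2+\cdots$ in $X$. Then $F_2=Q_h(w_1,w_1)+2Q_h(u,w_2)$, and
$$w_1-w_0=2B(u,w_1-w_0)+2B(u,w_0),\qquad w_2=2B(u,w_2)+B(w_1,w_1).$$
The next two estimates hold for all $s$. By (4.8) and Proposition 3(c) with $(n,j)=(0,d)$,
$$\|(w_1-w_0)(s)\|_{H^d}\lesssim\delta^{1/2}L'^{2d+4}N'^{-1/3}\langle s\rangle^2.$$
Together with (4.8) and $\|w_0\|_{H^d}\lesssim\delta^{1/2}L'^{2d}$, this gives
$$\|w_1\otimes w_1(s)\|_{H^2}\lesssim\delta L'^{4d+8}N'^{-1/3}\langle s\rangle^4.$$
Proposition 3(c) with $(n,j)=(4,0)$ gives the same bound for $\|w_2(s)\|_2$, with $\langle s\rangle^6$ in place of $\langle s\rangle^4$. By (4.9), for $|s|\le L'^3$,
$$|F_2-Q_h(w_0,w_0)|\lesssim\delta L'^{4d+26}N'^{-1/3}R'^{\ell-2}. \tag{4.11}$$

**Step 6: cancellation.** For $|s|\le L'^3$, each $\xi$-derivative of $e^{-is|\xi|^2}b_je_j$ costs $O(L'^4)$. Hence $\||x|^nw_0\|_2\lesssim\delta^{1/2}L'^{d/2}N'^n$, and removing the cutoff from $Q_h(w_0,w_0)$ makes a negligible error. Since $\Delta h=0$, what remains is
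$$\int w_0\otimes w_0:\nabla^2h\,dx=\sum_{k,l}\int\hat w_{0,k}(-\xi)\,(\partial_k\partial_lh)(i\nabla_\xi)\,\hat w_{0,l}(\xi)\,d\xi.$$
Different $v_j$ do not interact here, because their Fourier supports are symmetric and disjoint.

The terms in which some derivative does not produce a factor $N'\nabla\psi_j$ total $O(\delta L'^{d+4}N'^{\ell-3})$. By (4.6), the remaining term equals
$$\int_0^\infty e^{-2is\rho^2}(N'/\rho)^{\ell-2}\sum_jb_j(\rho)^2\kappa_j(h)\,\rho^{d-1}d\rho=-\int e^{-is\mu}\beta^2\widetilde E_h\,d\mu.$$
By (4.5), this is $-M_h(a)$ up to a negligible error.

Combining this with (4.10), Step 4 and (4.11), we obtain
$$|M_h(a+v)|\lesssim\delta L'^{4d+26}N'^{-1/3}R'^{\ell-2}\qquad(|s|\le L'^3).$$
Integrate in $s$ and add the negligible tail. Since $N'^{1/12}\ge L'^{4m/3}$, for large $L$ we get
$$\|E_h(a+v)\|_\infty\le C\delta L'^{4d+29}N'^{-1/3}R'^{\ell-2}\le\delta N'^{-1/4}R'^{\ell-2}\le\delta'R'^{\ell-2}.$$
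As $m'^2\le\Lambda$, the field $a+v$ is $(m',L')$-accurate. ∎

## 5. Proof of the theorem

By the scaling $U\mapsto\lambda U(\lambda^2t,\lambda x)$, we may assume $\operatorname{supp}\hat\phi\subset\{|\xi|^2\ge4\}$.

**Choice of thresholds.** Call $m$ the *level* of an application of Proposition 8. Take $k_m$ increasing in $m$. Enlarge $L_m$ so that every run of consecutive steps at level $m$, starting from $L\ge L_m$, satisfies
$$\sum\frac1L\le2^{-m},\qquad\sum\|v\|_{k_{m+1},L',N'}\le2^{-m}r_0,\qquad\sum\|v\|_{\lfloor m/100\rfloor,1,1}\le2^{-m}. \tag{5.1}$$
This is possible by (4.2), since each step replaces $L$ by $L^{1+1/m}$. For the last sum, use
$$\|v\|_{k,1,1}\le N'^k\|v\|_{k,L',N'}\le C_mL^{m^2/5-m^2/3}\qquad(k\le m/100).$$

**Start.** Fix an initial level $m\ge200K$ with $4m(1-2/p)\ge d+1$. Apply Lemmas 4 and 5, at fixed scales, to $z\phi$ for small complex $z$. They show that $E_h(z\phi)(\mu)$ is holomorphic in $z$ and bounded uniformly in $\mu$. It vanishes to second order at $z=0$, since $f$ is quadratic in $u$. Hence, for some $A>0$,
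$$\|E_h(\varepsilon\phi)\|_\infty\le A\varepsilon^2\qquad\text{for unit }h\in\mathcal H_\ell,\quad2\le\ell\le m^2.$$
Define the initial $L$ by $L^{-m^2}=A\varepsilon^2$. For small $\varepsilon$, we have $L\ge L_m$, the datum $\varepsilon\phi$ is $(m,L)$-accurate, and $\|\varepsilon\phi\|_{k_m,L,N}\le r_0/16$.

**Induction.** Suppose we enter level $m$ with an $(m,L)$-accurate datum $a$, with $L\ge L_m$ and $\|a\|_{k_m,L,N}\le r_0/4$. By (5.1), this norm stays below $r_0/2$ during any run at level $m$. Throughout the construction, (5.1) also keeps the norm $\|\cdot\|_0$ below $r_0/8$ and the support parameter $\sigma$ above $7/2$. We may therefore take as many steps at level $m$ as we wish.

Take finitely many steps with $m'=m$, followed by one with $m'=m+1$. Choose their number so large that, at the final scales, $L\ge L_{m+1}$ and the entering datum satisfies $\|a\|_{k_{m+1},L,N}\le3r_0/16$. This is possible because that norm tends to $\|a\|_0\le r_0/8$. By (5.1), the new datum meets the entry conditions for level $m+1$.

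**Limit.** We obtain a sequence $a_n$ whose levels tend to infinity. By the last bound in (5.1), it converges in the Schwartz topology to a real $a_\infty\in\mathcal D$ with $\|a_\infty\|_0\le r_0/8$.

For each $k$, all the $a_n$ and $a_\infty$ satisfy (3.1) at one common pair of scales. Since $\Phi(a_n)\to\Phi(a_\infty)$ in $X$, dominated convergence using (3.2) and (3.3) gives $E_h(a_n)\to E_h(a_\infty)$. On the other hand, let $(m,L)$ be the parameters of $a_n$. For a fixed unit $h\in\mathcal H_\ell$, accuracy gives
$$\|E_h(a_n)\|_\infty\le L^{-m^2+(16m+4)(\ell-2)}\longrightarrow0.$$
So $E_h(a_\infty)=0$ for every $h$. Proposition 6 provides a solution $(U_\varepsilon,P_\varepsilon)$ satisfying (1.1).

**The initial value.** By (4.3) and the choice of the initial level, every correction satisfies $\|v\|_{L^p}\le\delta^{1/2}/L$ and $\|v\|_0\le\delta^{1/3}$. The numbers $\delta$ start at $A\varepsilon^2$ and decrease at least by a factor $8$ at each step. The initial $L$ tends to infinity as $\varepsilon\to0$. Hence
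$$\|a_\infty-\varepsilon\phi\|_{L^p}=o(\varepsilon),\qquad\|a_\infty\|_0=O(\varepsilon^{2/3}).$$
Proposition 6 and the embedding $H^d\subset L^p$ give $\|U_\varepsilon(0)-a_\infty\|_{L^p}=O(\varepsilon^{4/3})$. Thus $\|U_\varepsilon(0)-\varepsilon\phi\|_{L^p}=o(\varepsilon)$. In particular, $U_\varepsilon\ne0$ when $\phi\ne0$ and $\varepsilon$ is small. ∎
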